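# Uniqueness of Equilibrium for Split–Merge Dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish uniqueness of the invariant law of the split–merge chain on partitions of unit mass, for every value of its parameter. In this chain, blocks of sizes $p_i$ and $p_j$ merge at rate $2p_ip_j$, and a block of size $p_i$ splits at a uniform point at rate $\theta p_i^2$. The Poisson–Dirichlet law $\mathrm{PD}(\theta)$ is invariant.

Vershik conjectured that there is no other invariant law when $\theta=1$. This was proved by Diaconis, Mayer-Wolf, Zeitouni and Zerner, and again by Schramm, whose coupling is suited to $\theta\le1$. We handle all $\theta>0$ and a class of non-uniform splitting laws, and we prove convergence from every initial partition.

We start from the coupling that Olesker-Taylor uses for rewired perfect matchings, which keeps unmatched blocks from becoming small. We apply the results to the Metropolis transposition chain for the Ewens measure. Its large cycles are Poisson–Dirichlet as soon as they appear, and its cycle type has cutoff from the worst starting point.

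*Keywords:* split–merge, coalescence–fragmentation, Poisson–Dirichlet law, coupling, cutoff

*MSC 2020:* 60J25, 60J27, 60J90, 60C05

## 1 Introduction

### 1.1 Model Set-Up

We study a Markov chain on the space of partitions
$$\mathfrak P:=\Big\{p=(p_1,p_2,\dots)\ \Big|\ p_1\ge p_2\ge\dots\ge0,\ \ |p|:=\sum_i p_i\le1\Big\}.$$
The non-zero entries of $p$ are its *blocks* and $|p|$ is its *mass*. Write $\mathfrak P_1$ for the partitions of mass $1$. A partition is *finite* if it has finitely many blocks.

**Definition 1.1 (Split–Merge Chain).** Let $\theta>0$ and let $\sigma$ be a probability measure on $(0,\frac12]$. The *split–merge chain* runs in continuous time, as follows:

- each unordered pair of blocks $p_i,p_j$ merges into $p_i+p_j$ at rate $2p_ip_j$;
- each block $p_i$ splits into $up_i$ and $(1-u)p_i$ at rate $\theta p_i^2$, where $u\sim\sigma$.

The blocks are re-ranked after each jump. We denote the generator by $L$.

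The total jump rate is at most $\Lambda:=\max\{1,\theta\}$, and mass is conserved. The rates are quadratic, so if $(X_t)$ is the chain started from $p$, then $(mX_{m^2t})$ is the chain started from $mp$. We call this *scaling*.

There is also a discrete-time version. It samples two blocks in a size-biased way, merges them with probability $\beta_m$ if they differ and splits the block with probability $\beta_s$ if they agree. Its kernel on $\mathfrak P_1$ is $I+\beta_mL$, with $\theta=\beta_s/\beta_m$, so it has the same invariant laws.

**Definition 1.2 (Regular Splitting Law).** We call $\sigma$ *regular* if there are $c_0\ge0$ and $\alpha\in(1,2]$ with
$$\int_0^\infty u^{-\alpha}\,|\sigma-c_0\,\mathrm{Leb}|(du)<\infty .$$

The uniform law is regular, with $c_0=\alpha=2$. So is any law which has a Hölder continuous density on some interval $[0,\delta]$, whatever its behaviour elsewhere.

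We also study a counterpart on permutations.

**Definition 1.3 (Cycle Chain).** Give each pair $\{i,j\}\subseteq\{1,\dots,n\}$ a *merge clock* of rate $2/n^2$ and a *split clock* of rate $2\theta/n^2$. Multiply the current permutation by the transposition $(i\,j)$ in two cases:

- the merge clock rings while $i$ and $j$ are in different cycles;
- the split clock rings while they are in the same cycle.

The *cycle chain* is the sequence of ranked cycle lengths, divided by $n$.

Up to a constant time change, the permutation follows the Metropolis chain for the Ewens measure, which is proportional to $\theta^{\#\text{cycles}}$. The cycle chain is itself Markov. Cycles of lengths $\ell$ and $\ell'$ merge at rate $2\ell\ell'/n^2$. A cycle of length $\ell$ splits into $(k,\ell-k)$ at rate $\theta\ell/n^2$ for each $1\le k<\ell$.

### 1.2 Convergence and Mixing Definitions

We equip $\mathfrak P$ with the supremum norm. It is then compact, with diameter $1$, and $\Rightarrow$ denotes weak convergence for this topology. We often use the fact that ranking is a contraction in this norm. For a law $\mu$ on $\mathfrak P$, write $m\cdot\mu$ for the law of $mP$, where $P\sim\mu$.

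The law $\mathrm{PD}(\theta)$ is obtained by ranking $B_1,(1-B_1)B_2,(1-B_1)(1-B_2)B_3,\dots$, where the $B_i$ are independent $\mathrm{Beta}(1,\theta)$ variables. It is invariant for the split–merge chain when $\sigma$ is uniform [MZZ02, Pit02].

Write $d_n(t)$ for the total variation distance of the cycle chain from equilibrium at time $t$, maximised over initial states.

### 1.3 Main Theorems

**Theorem 1.4 (Uniqueness and Convergence).** *Let $\theta>0$ and let $\sigma$ be regular.*

1. *The split–merge chain has exactly one invariant law $\mu_*$ on $\mathfrak P_1$. If $\sigma$ is uniform, then $\mu_*=\mathrm{PD}(\theta)$.*
2. *From every $p\in\mathfrak P$, we have $X_t\Rightarrow|p|\cdot\mu_*$ as $t\to\infty$.*
3. *The invariant laws on $\mathfrak P$ are precisely the mixtures of the laws $m\cdot\mu_*$ with $m\in[0,1]$.*

**Theorem 1.5 (Emergence of Large Cycles).** *Let $\theta>0$ and $c>1$. Let $z\in(0,1)$ solve $1-z=e^{-cz}$. Start the cycle chain $X^n$ from the identity permutation. Then $X^n_{cn/2}\Rightarrow z\cdot\mathrm{PD}(\theta)$ as $n\to\infty$.*

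**Theorem 1.6 (Cutoff for the Cycle Chain).** *For every $\theta>0$,*
$$\lim_{c\to\infty}\liminf_{n\to\infty}d_n\big(\tfrac12n\log n-cn\big)=1\qquad\text{and}\qquad\lim_{c\to\infty}\limsup_{n\to\infty}d_n\big(\tfrac12n\log n+cn\big)=0 .$$

Theorem 1.4 is our main result. It gives no rate of convergence, and it does not cover laws $\sigma$ whose density is unbounded as $u\to0$. Theorem 1.6 concerns the cycle type rather than the whole permutation.

### 1.4 Related Previous Work

Tsilevich [Tsi00] proved that $\mathrm{PD}(1)$ is invariant when $\theta=1$ and $\sigma$ is uniform. Mayer-Wolf, Zeitouni and Zerner [MZZ02] introduced the family with general $(\theta,\sigma)$. For uniform $\sigma$, they proved that $\mathrm{PD}(\theta)$ is invariant and is unique within a class of 'analytic' laws. They left unrestricted uniqueness open. Pitman [Pit02] gave another proof of invariance.

Diaconis, Mayer-Wolf, Zeitouni and Zerner [DMZZ04] settled the case $\theta=1$, which was Vershik's conjecture, using characters of the symmetric group. Schramm [Sch05] gave a proof by coupling, and also proved Theorem 1.5 for $\theta=1$.

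Schramm's coupling tolerates the rejection of *splits*, which corresponds to $\theta<1$. Björnberg, Kotowski, Lees and Miłoś [BKLM19] use it with $\theta=\frac12$. Uniqueness for $\theta\le1$ is used by Chleboun, Gabriel and Grosskinsky [CGG22] for condensing particle systems.

To the best of our knowledge, uniqueness has remained open for every $\theta>1$, where *merges* are rejected. This range includes $\theta=2$, which underlies the conjectured loop statistics of the quantum Heisenberg ferromagnet; see [GUW11].

Berestycki, Schramm and Zeitouni [BSZ11] modified Schramm's coupling to obtain mixing times, and Berestycki and Şengül [BŞ19] developed the method further. Olesker-Taylor [OT21] carried it over to perfect matchings. There, the cycle structure is a coalescence–fragmentation chain which rejects half of its splits.

For $\theta=1$ and $\theta=\frac12$, cutoff for the cycle chain goes back to [DS81] and [DH02], respectively. Diaconis and Hanlon [DH92] diagonalised the chain for general $\theta$ using Jack polynomials, and Jiang [Jia15] obtained sharp rates from the identity. Theorem 1.6 covers all initial cycle types and uses no eigenfunctions.

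## 2 Outline of Approach and Comparison with [OT21]

**§3: Counting Blocks.** We obtain three estimates by counting blocks. They say that small fragments are created slowly, that large blocks are common and that invariant laws put little mass in small blocks. Identities of the last kind already appear in [MZZ02].

**§4: Coupling Finite Partitions.** We couple two chains so that their smaller fragments agree as often as possible. The chains then coalesce in a time governed by the reciprocals of their smallest blocks.

**§5: Uniqueness.** An invariant partition may have infinitely many blocks, so we discard those smaller than $\varepsilon$. The coupling then takes time of order $1/\varepsilon$. The discarded blocks also begin to interfere at time of order $1/\varepsilon$, but they stay away for $R/\varepsilon$ with probability bounded below uniformly in $\varepsilon$. This is enough to identify an ergodic average. The principle that a coupling of positive probability suffices is familiar from asymptotic coupling; see [HMS11].

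**§6: Convergence.** Limit points of the chain are invariant. We show that they do not lose mass.

**§7–§8: Permutations.** Theorem 1.5 follows from §6 and an auxiliary Erdős–Rényi graph, as in [Sch05]. Theorem 1.6 follows from a burn-in period and then the coupling, as in [BSZ11, OT21].

**Comparison with [OT21].** The argument there rests on two properties of a coupling of partitions. First, no very small unmatched block is created, thanks to a device from [BSZ11]. Second, the number of unmatched blocks never increases.

The second property fails when $\theta>1$. Suppose that one system has blocks $a,s$ where the other has $a+s$. The first merges them at rate $2as$, while the second has an excess splitting rate of $2\theta as$. For $\theta>1$, some of these splits have no merge to be paired with.

We keep the first property and give up the second. The new point in §4 is that the first property alone yields a Foster–Lyapunov inequality, whatever the value of $\theta$.

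## 3 Counting Blocks

We treat the split–merge chain and the cycle chain together. In both, blocks $s,s'$ merge at rate $2ss'$. A block $s$ splits into $x\le s/2$ and $s-x$ at some rate $\nu_s(dx)$, which we call its *shedding measure*.

Throughout, $\sigma$ is regular, and constants depend only on $\theta$ and $\sigma$ unless stated otherwise. Write
$$S(p):=\sum_ip_i^2\qquad\text{and}\qquad G_y(p):=\sum_ip_i\mathbf 1\{p_i>y\}.$$
The function $S$ is continuous on $\mathfrak P$, and $G_y$ is lower semicontinuous.

**Lemma 3.1 (Shedding Measures).** *For either chain, there are a constant $\kappa$ and a measure $\lambda$ on $(0,\infty)$ such that, for all block sizes $s$ and all $y>0$,*
$$\nu_s\big((0,\infty)\big)\le\theta s^2,\qquad\nu_s\big((0,y]\big)\le\kappa sy,\qquad\int x^{-\alpha}\,|\nu_s-s\lambda|(dx)\le\kappa s^{2-\alpha}.$$
*For the cycle chain, $\alpha=2$ and $\kappa$ does not depend on $n$.*

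*Proof.* For the split–merge chain, $\nu_s$ is the image of $\theta s^2\sigma$ under $u\mapsto su$. Take $\lambda:=\theta c_0\,\mathrm{Leb}$. The third bound is Definition 1.2 after this change of variables. That definition also gives $\sigma((0,x])\le c_0x+Cx^\alpha$, hence $\sigma((0,x])\le C'x$. This is the second bound.

For the cycle chain, let $\lambda$ give mass $2\theta/n$ to each point $k/n$ with $k\ge1$. Let $s=\ell/n$. Then $\nu_s\le s\lambda$, with equality on $(0,s/2)$. This gives the second bound. The integral is at most $2\theta\ell\sum_{k\ge\ell/2}k^{-2}\le8\theta$.

The first bound is immediate for both chains. ∎

**Lemma 3.2 (Small Fragments Are Rare).** *For either chain, splits create fragments of size at most $y$ at total rate at most $\kappa'y$, where $\kappa':=\kappa+2\theta$. Consequently,*
$$\mathbb E\big[(G_y(X_0)-G_y(X_t))_+\big]\le\kappa'y^2t .$$

*Proof.* The smaller fragments contribute at most $\sum_s\kappa sy\le\kappa y$. The larger fragment has size at most $y$ only if $s\le2y$, and these blocks split at total rate at most $2\theta y$.

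The quantity $G_y$ decreases only when such a fragment is created, and by at most $y$ per fragment. ∎

**Lemma 3.3 (Large Blocks Are Common).** *For either chain and all $y,w>0$,*
$$(1+\theta)\int_0^w\mathbb E\,S(X_t)\,dt\ \ge\ w\,\mathbb E\big[G_y(X_0)^2\big]-1/y .$$

*Proof.* Mark the blocks of $X_0$ which are larger than $y$; there are at most $1/y$ of them. Mark every block produced by a split or merge which involves a marked block. The marked mass never decreases.

The number of marked blocks rises by one at rate at most $\theta S(X_t)$. It falls by one at rate at least $G_y(X_0)^2-S(X_t)$. Since it stays non-negative, the claim follows on taking expectations. ∎

**Lemma 3.4 (Estimates for Invariant Laws).** *Let $\mu$ be an invariant law of the split–merge chain on $\mathfrak P$. Then*
$$(1+\theta)\,\mu(S)=\mu\big(|p|^2\big).\tag{3.1}$$
*If $\mu(\mathfrak P_1)=1$, then, for all $y>0$,*
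$$\mu(1-G_y)\le Cy\qquad\text{and}\qquad\mu\Big(\sum_{i:\,p_i>y}p_i^{-\alpha}\Big)\le Cy^{-\alpha}.\tag{3.2}$$

*Proof.* Let $N_y\le1/y$ count the blocks larger than $y$, and let $S_y$ be the sum of their squares. The count changes in three ways.

- Two such blocks merge at rate $G_y^2-S_y$, which lowers it by one.
- Two smaller blocks merge into one larger than $y$ at some rate $\chi_y\le(|p|-G_y)^2$, which raises it by one.
- A block larger than $y$ splits. This changes the count by one minus the number of fragments of size at most $y$.

Hence
$$LN_y=(1+\theta)S_y-G_y^2+\chi_y-r_y,$$
where $0\le r_y\le\kappa'y$ by Lemma 3.2. Invariance gives $\mu(LN_y)=0$. Letting $y\to0$ proves (3.1).

Now suppose that $\mu(\mathfrak P_1)=1$. Subtracting (3.1) from the equation $\mu(LN_y)=0$ gives
$$\mu(1-G_y^2)+\mu(\chi_y)=(1+\theta)\,\mu(S-S_y)+\mu(r_y)\le(1+\theta+\kappa')\,y .$$
This proves the first part of (3.2).

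For the second part, the blocks in $(2^ky,2^{k+1}y]$ contribute at most $(2^ky)^{-\alpha-1}(1-G_{2^{k+1}y})$. Take expectations and sum over $k\ge0$. ∎

## 4 The Coupling of Two Finite Systems

### 4.1 Definition of the Coupling

This section also applies to both chains. A state of the coupling is a triple $(Z,A,B)$ of finite multisets of block sizes. The two systems are
$$X:=Z\uplus A\qquad\text{and}\qquad Y:=Z\uplus B,$$
and each has mass $1$. Blocks in $Z$ are *matched*, and those in $A$ or $B$ are *unmatched*. The multisets $A$ and $B$ have the same mass, which we denote by $m>0$.

Set $\nu_A:=\sum_{a\in A}\nu_a$ and $\nu_B:=\sum_{b\in B}\nu_b$. To *select a parent of $x$ in $A$* means to choose $a\in A$ with probability $\frac{d\nu_a}{d\nu_A}(x)$, and similarly in $B$.

**Algorithm 4.1 (Coupling of Partitions).** The triple makes the following jumps.

- **(a)** Blocks of $Z$ split, and merge with each other, at the usual rates. The results stay in $Z$.
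- **(b)** For each $z\in Z$, $a\in A$ and $b\in B$, at rate $2zab/m$, delete $z$ and replace $a,b$ by $a+z,\,b+z$.
- **(c)** Blocks $a,a'\in A$ merge at rate $2aa'$. Blocks of $B$ do the same, independently.
- **(d)** At rate $(\nu_A\wedge\nu_B)(dx)$, select parents $a\in A$ and $b\in B$ of $x$. Replace them by $a-x$ and $b-x$, and add $x$ to $Z$.
- **(e)** At rate $(\nu_A-\nu_B)_+(dx)$, select a parent $a\in A$ of $x$ and replace it by the two unmatched blocks $a-x$ and $x$. Do the same in $B$ at rate $(\nu_B-\nu_A)_+(dx)$.

Let $\tau$ be the first time that $A$ and $B$ each consist of a single block. Then $X_\tau=Y_\tau$, and we run the two systems together from then on.

This is a genuine coupling. In (b), summing over $b$ shows that $z$ merges with $a$ at rate $2za$. In (d) and (e) together, $a$ sheds $x$ at rate $\nu_a(dx)$. The same holds for $Y$, by symmetry. Every jump moves at least one system, so the total jump rate is at most $2\Lambda$.

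### 4.2 The Coupling Time

For a finite multiset $p$ of block sizes, define
$$W(p):=\Big(\sum_{s\in p}s^{-\alpha}\Big)^{1/\alpha}.$$

**Proposition 4.2 (Coupling Time).** *Let $p,q\in\mathfrak P_1$ be finite states of either chain. Start Algorithm 4.1 from $(\varnothing,p,q)$. Then*
$$\mathbb E\,\tau\le C\big(W(p)+W(q)\big).$$
*For the cycle chain, $C$ does not depend on $n$.*

The key to the proposition is the following drift estimate. Write $\mathcal L$ for the generator of the triple, and abbreviate $W:=W(A\uplus B)\ge1$.

**Lemma 4.3 (Drift of the Unmatched Blocks).** *Let $K:=1+3\theta+\kappa$. Before time $\tau$,*
$$\mathcal LW\le4K^2W^{1-\alpha}-\tfrac18S(X).$$

We first deduce the proposition from the lemma, by a Foster–Lyapunov argument in the style of [MT09].

*Proof of Proposition 4.2.* The drift in Lemma 4.3 is weak when $S(X)$ is small. In that case, the number $N$ of blocks of $X$ tends to fall, since
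$$\mathcal LN\le\theta S(X)-\big(1-S(X)\big).$$
Set $F:=8(1+\theta)W+N$ and $K':=32(1+\theta)K^2$. The terms in $S(X)$ cancel, leaving $\mathcal LF\le K'W^{1-\alpha}-1$. Choose $R$ with $K'R^{1-\alpha}=\frac12$. Then
$$\mathcal LF\le-\tfrac12+K'\,\mathbf 1\{W\le R\}.$$
Since $F\ge0$, Dynkin's inequality at time $\tau\wedge t$, followed by the limit $t\to\infty$, gives
$$\tfrac12\,\mathbb E\,\tau\le F_0+K'\,\mathbb E\int_0^\tau\mathbf 1\{W_t\le R\}\,dt .\tag{4.1}$$

Suppose that $W\le R$. Every unmatched block then has size at least $1/R$, so $A$ and $B$ each have at most $R$ blocks. Thus at most $2R$ consecutive jumps of type (c) lead to $\tau$. Each has rate at least $2/R^2$, out of a total rate of at most $2\Lambda$. Hence $\tau$ occurs within one time unit with probability at least some constant $\rho>0$.

Make such an attempt on first visiting $\{W\le R\}$, and again on the first visit after each failed attempt has ended. The integral in (4.1) is at most the number of attempts, whose mean is at most $1/\rho$.

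Finally, $W_0\le W(p)+W(q)$. Also $N_0\le W(p)$, because $p$ has a block of size at most $1/N_0$. ∎

*Proof of Lemma 4.3.* Let $V:=W^\alpha=\sum s^{-\alpha}$. In this proof, unlabelled sums run over $s\in A\uplus B$.

*Splits.* An unmatched block $s$ splits at rate at most $\theta s^2$. Its larger fragment has size at least $s/2$, so that fragment raises $V$ by at most $3s^{-\alpha}$.

The smaller fragment is unmatched only in jumps of type (e). As $A$ and $B$ have equal mass,
$$\nu_A-\nu_B=\sum_{a\in A}(\nu_a-a\lambda)-\sum_{b\in B}(\nu_b-b\lambda).$$
Lemma 3.1 therefore gives
$$\int x^{-\alpha}\,|\nu_A-\nu_B|(dx)\le\kappa\sum s^{2-\alpha}.$$
In total, splits contribute at most $(3\theta+\kappa)\sum s^{2-\alpha}$ to $\mathcal LV$.

*Merges.* No merge increases $V$. Rank the blocks of $X$ in non-increasing order, breaking ties arbitrarily. For $s\in A$, let $J(s)$ be the total size of $s$ and all blocks of $X$ ranked before it. Define $J(s)$ for $s\in B$ in the same way, using $Y$.

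A block $s\in A$ merges with a block ranked before it at rate $2s(J(s)-s)$. Such a merge lowers $\sum_{a\in A}a^{-\alpha}$ by at least $\frac12s^{-\alpha}$, whether or not the other block is matched. The same holds for $B$. Combining this with the bound for splits,
$$\mathcal LV\le\sum s^{1-\alpha}\big(Ks-J(s)\big).$$

If $s$ has rank at least $2K$ in its system, then $J(s)\ge2Ks$, so $Ks-J(s)\le-\frac12J(s)$. There are at most $4K$ other unmatched blocks, and each has $Ks^{2-\alpha}\le K$. Thus
$$\mathcal LV\le4K^2-\tfrac12\sum s^{1-\alpha}J(s).\tag{4.2}$$

*A lower bound on the last sum.* Let $z_*$ be the size of the largest matched block, or $0$ if there is none. Then $J(s)\ge z_*$ for every unmatched $s$.

Next, list the blocks of $A$ in rank order as $s_1\ge s_2\ge\cdots$. We have $s_is_j^{1-\alpha}\ge s_js_i^{1-\alpha}$ for $i\le j$. Hence
$$\sum_js_j^{1-\alpha}J(s_j)\ge\sum_{i\le j}s_is_j^{1-\alpha}\ge\tfrac12m\sum_js_j^{1-\alpha}.$$
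The same holds for $B$.

The largest block of $X$ has size at least $S(X)$, and it is either matched or contained in $A$. So $\max\{z_*,m\}\ge S(X)$. Combining these observations,
$$\sum s^{1-\alpha}J(s)\ge\tfrac12S(X)\sum s^{1-\alpha}\ge\tfrac12S(X)\,W^{\alpha-1}.$$
The last step uses subadditivity of $x\mapsto x^{(\alpha-1)/\alpha}$.

Now (4.2) gives $\mathcal LV\le4K^2-\frac14S(X)W^{\alpha-1}$. Concavity of $v\mapsto v^{1/\alpha}$ gives $\mathcal LW\le\alpha^{-1}W^{1-\alpha}\mathcal LV$. The lemma follows, as $\frac12\le\alpha^{-1}\le1$. ∎

## 5 Uniqueness of the Invariant Law

We use two standard facts about Markov processes on Polish spaces. Every invariant law is a mixture of ergodic ones. Under an ergodic law, time averages of a bounded measurable function converge almost surely to its mean.

**Proposition 5.1 (Uniqueness).** *The split–merge chain has at most one invariant law on $\mathfrak P_1$.*

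*Proof.* Let $\mu$ be an ergodic invariant law on $\mathfrak P_1$, and let $f:\mathfrak P\to\mathbb R$ be $1$-Lipschitz. Its oscillation is at most $1$. For a trajectory $Y$, write
$$\mathcal A_T(Y):=\frac1T\int_0^Tf(Y_t)\,dt .$$
Let $X^*$ be the chain started from $(1,0,0,\dots)$. We show that
$$\mathbb E\,\big|\mathcal A_T(X^*)-\mu(f)\big|\to0\qquad\text{as }T\to\infty.\tag{5.1}$$
The process $X^*$ does not depend on $\mu$, so this determines $\mu$ and proves the proposition.

Fix $\eta>0$ and $R\ge1$, and set $\varepsilon:=R/T$. Let $X$ be the chain with $X_0\sim\mu$.

*Truncation.* Let $m:=G_\varepsilon(X_0)$. Let $p^\varepsilon$ consist of the blocks of $X_0$ larger than $\varepsilon$, divided by $m$. By (3.2) and Markov's inequality, there is an $M$, depending on $\eta$ but not on $R$ or $T$, such that
$$\mathcal G:=\big\{1-m\le M\varepsilon\ \text{ and }\ W(p^\varepsilon)\le M/\varepsilon\big\}$$
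has probability at least $1-\eta$. Take $T$ so large that $M\varepsilon\le\min\{\eta,\frac12\}$. In particular, $m\ge\frac12$ on $\mathcal G$.

*Keeping the small blocks away.* Divide the blocks of $X_0$ into two families: those larger than $\varepsilon$, and the rest. Until the first merge between the families, their masses remain $m$ and $1-m$. So that merge occurs at the constant rate $2m(1-m)$.

Given $X_0$, we can therefore construct $X$ up to that merge from three independent objects: the evolutions of the two families and an exponential clock of rate $2m(1-m)$. By scaling, the first family evolves as $(mX^\varepsilon_{m^2t})_{t\ge0}$, where $X^\varepsilon$ is a split–merge chain started from $p^\varepsilon$.

Let $E$ be the event that the clock does not ring by time $T/m^2$. On $\mathcal G$,
$$\mathbb P(E\mid X_0,X^\varepsilon)=e^{-2(1-m)T/m}\ge e^{-4MR}.$$
On $\mathcal G\cap E$, we have $\|X_t-X^\varepsilon_{m^2t}\|_\infty\le1-m\le\eta$ for all $t\le T/m^2$. Hence $|\mathcal A_{T/m^2}(X)-\mathcal A_T(X^\varepsilon)|\le\eta$ on this event. It follows that
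$$\mathbb P\big(\mathcal G,\ |\mathcal A_T(X^\varepsilon)-\mu(f)|>2\eta\big)\le e^{4MR}\ \mathbb P\Big(\sup_{T'\ge T}|\mathcal A_{T'}(X)-\mu(f)|>\eta\Big).\tag{5.2}$$
The factor $e^{4MR}$ does not depend on $T$. By the ergodic theorem, the right-hand side tends to $0$ as $T\to\infty$.

*Coupling.* Given $X_0$, couple $X^\varepsilon$ with $X^*$ using Algorithm 4.1. Their averages differ by at most $\tau/T$. On $\mathcal G$, Proposition 4.2 gives
$$\mathbb E\big[\,|\mathcal A_T(X^\varepsilon)-\mathcal A_T(X^*)|\ \big|\ X_0\big]\le\frac{C(M/\varepsilon+1)}{T}=\frac{CM}{R}+\frac CT .$$
Together with (5.2) and $\mathbb P(\mathcal G^c)\le\eta$, this yields
$$\limsup_{T\to\infty}\mathbb E\,\big|\mathcal A_T(X^*)-\mu(f)\big|\le3\eta+CM/R .$$
Let $R\to\infty$ and then $\eta\to0$ to obtain (5.1). ∎

## 6 Convergence to Equilibrium

In this section, $X^n$ is a sequence of chains with arbitrary initial laws. Either each is the split–merge chain with parameters $(\theta,\sigma)$, or $X^n$ is the cycle chain on $n$ points. In the second case, 'invariant' refers to the split–merge chain with uniform $\sigma$. All random times are independent of the chains.

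Each chain is a discrete-time chain observed after $\mathrm{Poisson}(\Lambda t)$ steps. Hence
$$\big\|\,\mathrm{Law}(X^n_t)-\mathrm{Law}(X^n_{t'})\big\|_{\mathrm{TV}}\to0\qquad\text{when }t\to\infty\text{ and }|t-t'|=o(\sqrt t),\tag{6.1}$$
uniformly in $n$.

**Lemma 6.1 (Limit Points Are Invariant).** *If $T_n\to\infty$ in probability, then every weak limit point $\mu$ of $X^n_{T_n}$ is invariant.*

*Proof.* Let $f$ be $1$-Lipschitz. A jump involving a block of rank greater than $k$ changes $f$ by at most $1/k$. So $Lf$ is a uniform limit of finite sums of continuous functions, and hence is continuous.

Let $L_n$ be the generator of $X^n$. For the cycle chain, the splitting term of $L_nf$ is a Riemann sum for that of $Lf$, and the merging terms agree. Thus $L_nf-Lf\to0$ uniformly in both cases.

Let $\Pi\sim\mathrm{Poisson}(\Lambda t)$. The representation above gives
$$|\mathbb E\,L_nf(X^n_t)|\le2\Lambda\|f\|_\infty\,\|\mathrm{Law}(\Pi+1)-\mathrm{Law}(\Pi)\|_{\mathrm{TV}},$$
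which tends to $0$ as $t\to\infty$. Therefore $\mu(Lf)=0$. The finite signed measure $\mu L$ thus vanishes on Lipschitz functions, so it is zero. As $L$ is bounded, $\mu$ is invariant. ∎

Mass is not a continuous function on $\mathfrak P$, so it could be lost in the limit. The next result rules this out.

**Proposition 6.2 (No Loss of Mass).** *Let $t=t_n\to\infty$ and $z\in(0,1]$. Assume the following.*

1. *For all random times $T_n\le t$, every limit point of $X^n_{T_n}$ has mass at most $z$ almost surely.*
2. *With $y:=t^{-0.55}$, we have $G_y(X^n_{t-2t^{0.6}})\ge z-o(1)$ in probability.*

*Then every limit point of $X^n_t$ is invariant and has mass $z$ almost surely.*

*Proof.* Let $U$ be uniform on $[0,1]$. We use the following step twice.

*Step.* Suppose that $s\to\infty$, $s+w\le t$, $wy\to\infty$ and $G_y(X^n_s)\ge z-o(1)$ in probability. Then every limit point $\mu$ of $X^n_{s+Uw}$ is invariant and has mass $z$.

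Indeed, $\mu$ is invariant by Lemma 6.1. Lemma 3.3 and continuity of $S$ give $(1+\theta)\mu(S)\ge z^2$. Then (3.1) gives $\mu(|p|^2)\ge z^2$. The first assumption now forces $|p|=z$ almost surely.

*First application.* Take $s=t-2t^{0.6}$, $w=t^{0.6}$ and $y=t^{-0.55}$, and set $T:=s+Uw$. All limit points of $X^n_T$ have mass $z$.

Let $y':=t^{-0.4}$. For each fixed $x$, the function $G_x$ is lower semicontinuous and $G_{y'}\ge G_x$ for large $n$. Hence $G_{y'}(X^n_T)\ge z-o(1)$ in probability. By Lemma 3.2, the expected loss in $G_{y'}$ between times $T$ and $t-t^{0.45}$ is $O(t^{-0.8}t^{0.6})=o(1)$.

*Second application.* We may therefore apply the step with $s=t-t^{0.45}$, $w=t^{0.45}$ and $y'$ in place of $y$. This window has length $o(\sqrt t)$. By (6.1), $X^n_{s+Uw}$ and $X^n_t$ have the same limit points. ∎

*Proof of Theorem 1.4.* Start the split–merge chain from $p\in\mathfrak P_1$, and let $t\to\infty$ along any sequence. We apply Proposition 6.2 with $z=1$. The first assumption is trivial. The second follows from Lemma 3.2, since $G_y(p)\to1$ and $y^2t=t^{-0.1}\to0$.

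So every limit point of $X_t$ is an invariant law on $\mathfrak P_1$. Limit points exist by compactness, and they all coincide by Proposition 5.1. This proves existence, uniqueness and convergence on $\mathfrak P_1$. For uniform $\sigma$, the limit is the invariant law $\mathrm{PD}(\theta)$.

Part 2 for general $p\in\mathfrak P$ follows by scaling, which also shows that each $m\cdot\mu_*$ is invariant. Conversely, let $\mu$ be invariant on $\mathfrak P$. Starting the chain from $\mu$ and applying Part 2 gives $\mu=\int(|p|\cdot\mu_*)\,\mu(dp)$. ∎

## 7 Auxiliary Graph Process

Start the permutation of Definition 1.3 from the identity. Let $\Gamma_t$ be the graph whose edges are the pairs whose merge clock has rung by time $t$. This is an Erdős–Rényi graph with edge probability $1-e^{-2t/n^2}$. Every merge uses an edge of $\Gamma_t$, so each cycle lies within one component.

We use two classical facts about the graph $G(n,q)$; see [ER60].

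- If $nq\to c>1$, then with high probability the largest component has $(z+o(1))n$ vertices and every other component has $o(n)$.
- If $nq-\log n\to b$, then the number of isolated vertices converges in law to $\mathrm{Poisson}(e^{-b})$.

*Proof of Theorem 1.5.* We check the assumptions of Proposition 6.2 with $t=cn/2$. The first holds because, at all times up to $t$, each cycle lies within a component of $\Gamma_t$.

For the second, we follow an argument from [Sch05]. Let $s:=t-2t^{0.6}$ and $y:=t^{-0.55}$. Take a cycle at time $s$ and trace it backwards through merges only. This expresses it as a union of initial fixed points and fragments created by splits.

Suppose that no fragment occurs. Then the vertex set of the cycle has been a union of cycles at all earlier times. No edge of $\Gamma_s$ leaves this set, since such an edge would have caused a merge. The cycle is therefore a whole component.

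It follows that each cycle of rescaled length at most $y$ in the giant component contains a fragment of size at most $y$. Different cycles contain different fragments. By Lemma 3.2, the expected total mass of these cycles is at most $y\cdot\kappa'yt=o(1)$. The giant component of $\Gamma_s$ has mass $z+o(1)$, so $G_y(X^n_s)\ge z-o(1)$ in probability.

Every limit point of $X^n_t$ is thus invariant and has mass $z$. By Theorem 1.4, it equals $z\cdot\mathrm{PD}(\theta)$. ∎

## 8 Upper and Lower Bounds for Cutoff

Set $t_n:=\frac12n\log n$. We first show that the cycle chain has few short cycles at this time, whatever its initial state.

**Lemma 8.1 (Burn-In).** *For $n\ge2$ and any initial law, $\mathbb E\,W(X^n_{t_n})\le Cn$.*

*Proof.* Let $\varphi$ be the number of fixed points. Let $H$ be the sum of $\ell^{-2}$ over the cycles of length $\ell\ge2$. Then $W=n(\varphi+H)^{1/2}$.

A fixed point is absorbed at rate $\gamma:=2(n-1)/n^2$. Every other point becomes fixed at rate $2\theta/n^2$. Hence
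$$\mathbb E\,\varphi_t\le ne^{-\gamma t}+2\theta .\tag{8.1}$$

Splits contribute at most $(2\theta/n)\sum_kk^{-2}\le4\theta/n$ to $L_nH$. For merges, use $(\ell+\ell')^{-2}\le\frac18(\ell^{-2}+\ell'^{-2})$. Their contribution is at most
$$\sum_{\text{cycles}}\frac{2\ell(n-\ell)}{n^2}\,\ell^{-2}\Big(\tfrac18-\mathbf 1\{\ell\ge2\}\Big)\le\frac{\varphi}{4n}-\frac{7H}{2n}+\frac2n .$$
Thus
$$L_nH\le-\frac{7H}{2n}+\frac{\varphi}{4n}+\frac{4\theta+2}{n}.$$
We have $H_0\le n$ and $\frac7{2n}-\gamma\ge\frac3{2n}$. Integrating and using (8.1) gives $\mathbb E\,H_t\le C(ne^{-\gamma t}+1)$.

Finally, $ne^{-\gamma t_n}=n^{1/n}\le2$. The lemma follows from Jensen's inequality. ∎

*Proof of the Upper Bound in Theorem 1.6.* Start one cycle chain from an arbitrary state and another from equilibrium. Run them independently until time $t_n$, and then couple them using Algorithm 4.1.

By Lemma 8.1 and Proposition 4.2, the further time to coalesce has mean at most $Cn$. Markov's inequality gives $d_n(t_n+cn)\le C/c$. ∎

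*Proof of the Lower Bound in Theorem 1.6.* Start from the identity. Each isolated vertex of $\Gamma_{t_n-cn}$ is a fixed point at that time, and their number converges in law to $\mathrm{Poisson}(e^{2c})$.

In equilibrium, the mean number of fixed points is at most $2\theta$, by (8.1). Considering the event $\{\varphi\ge e^c\}$ gives
$$\liminf_{n\to\infty}d_n(t_n-cn)\ge\mathbb P\big(\mathrm{Poisson}(e^{2c})\ge e^c\big)-2\theta e^{-c}.$$
This tends to $1$ as $c\to\infty$. ∎
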